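\documentclass[10pt,reqno]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ei}{\mathbb E_\infty}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\bN}{\overline{\mathcal N}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fX}{\mathfrak X}
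\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\ps}{ps}

\title{\large\textbf{FORMAL GROUPS AND THE UNIVERSAL DEFORMATION\\ OF DE RHAM COHOMOLOGY}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mondal proved that de Rham cohomology, as a functor from smooth $\mathbb F_p$-algebras to $\Ei$-algebras, has a unique deformation over every ordinary Artinian local ring with residue field $\mathbb F_p$. We study its deformations over all Artinian $\Ei$-rings. There is a universal one, and the homotopy groups of its base form the $E_2$-page of the Adams--Novikov spectral sequence. Modulo $p$, the universal deformation is the periodic cyclic homology attached to the universal formal group. In particular, Mondal's theorem holds over an animated Artinian ring $A$ exactly when $\pi_iA=0$ for $i\ge 2p-3$, which answers a question of Antieau and Mathew. We also show that over ordinary rings, crystalline cohomology remains the only deformation when the multiplication is forgotten.
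\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview of the results}

Fix a prime $p$ and put $k=\mathbb F_p$. Algebraic de Rham cohomology is a functor $\dR\colon\Sm\to\CAlg_k$ from smooth $k$-algebras to $\Ei$-algebras over $k$. Mondal \cite[Thm.~1.1.1]{Mon} proved that this functor is formally \'etale: over an ordinary Artinian local ring with residue field $k$, its space of deformations is contractible, the only point being crystalline cohomology. At the end of his paper he records a question of Antieau and Mathew: is the same true over animated Artinian rings? We answer it by finding the universal deformation over all derived bases.

A connective $\Ei$-ring $A$ will be called \emph{Artinian} if $\bigoplus_i\pi_iA$ is finite and $\pi_0A$ is local with residue field $k$. Animated Artinian local rings with residue field $k$ give examples. As in \cite{Mon}, the space of deformations of $\dR$ over $A$ is
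\[
\Def(A):=\Fun(\Sm,\CAlg_A)\times_{\Fun(\Sm,\CAlg_k)}\{\dR\}.
\]

Let $\cM$ be the moduli stack of one-dimensional commutative formal groups, $\cM_k$ its reduction modulo $p$, and $\omega$ the line bundle of invariant differentials. To a formal group $G$, Moulinos, Robalo and To\"en \cite{MRT} attach a variant of Hochschild homology. Its periodic version $\HP^G$ is described in Section~\ref{sec:fg}. Letting $G$ vary, we obtain connective $\Ei$-rings
\[
\cN:=R\Gamma(\cM,\HP^G(\Z/\Z)),\qquad \bN:=R\Gamma(\cM_k,\HP^G(k/k))=\cN/p .
\]
The spectrum underlying $\cN$ is $\bigoplus_wR\Gamma(\cM,\omega^w)[2w]$. We write $\cN_p$ for its $p$-completion.

\begin{theorem}\label{main}
Let $p$ be any prime.
\begin{enumerate}
\item There is a connective $p$-complete $\Ei$-ring $\cR$ with $\Def(A)\simeq\Map(\cR,A)$, naturally in the Artinian $\Ei$-ring $A$.
\item There is an equivalence of spectra $\cR\simeq\cN_p$. Hence
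\[
\pi_n\cR\;\cong\bigoplus_{2w-s=n}H^s(\cM,\omega^w)\otimes\Z_p\;=\bigoplus_{2w-s=n}\Ext^{s,2w}_{MU_*MU}(MU_*,MU_*)\otimes\Z_p .
\]
For odd $p$ this is an isomorphism of graded rings.
\item The functor $P\mapsto R\Gamma(\cM_k,\HP^G(P/k))$ is a deformation of $\dR$ over $\bN$. The map of $\Ei$-rings $\cR\to\bN$ which classifies it identifies $\bN$ with $\cR/p$.
\end{enumerate}
\end{theorem}

Mondal's theorem is the statement that $\pi_0\cR=\Z_p$. The next nonzero homotopy group is generated by the class $\alpha_1$ in degree $2p-3$. This settles the question of Antieau and Mathew ring by ring.

\begin{corollary}\label{AM}
Let $A$ be an Artinian $\Ei$-ring, for instance an animated one. Then $\Def(A)$ is contractible if and only if $\pi_iA=0$ for all $i\ge 2p-3$. Over $k\oplus k[2p-3]$ there are exactly $p$ deformations.
\end{corollary}

\begin{corollary}\label{nolift}
The functor $\dR$ does not lift to a functor with values in $\Ei$-algebras over the $p$-completion of the sphere spectrum, of $ku$, or of $MU$.
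\end{corollary}

The computation behind Theorem~\ref{main} also removes the multiplicative structure from Mondal's characterization of crystalline cohomology. Let $\varphi$ denote the endomorphism of a functor on $\Sm$ induced by Frobenius.

\begin{theorem}\label{linear}
Let $(A,\mathfrak m)$ be an ordinary Artinian local ring with residue field $k$. Let $F\colon\Sm\to D(A)$ be any functor with an isomorphism $F\otimes^L_Ak\simeq\dR$ of functors to $D(k)$. Then $F$ is isomorphic, as a deformation, to $R\Gamma_{\mathrm{crys}}(\,\cdot\,/\Z_p)\otimes^L_{\Z_p}A$. Its automorphisms as a deformation form the discrete group $1+\mathfrak m[\varphi]$.
\end{theorem}

\noindent\textbf{Outline of the proof of Theorem~\ref{main}.} The ring $\cR$ is controlled by $\cA=k\otimes_\cR k$, which is dual to a summand of the stable operations on de Rham cohomology. We estimate $\cA$ from both sides.

\smallskip\noindent
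1. Functor cohomology shows that $\cA$ is no larger than the dual Steenrod algebra (Section~\ref{sec:ext}). This also gives the existence of $\cR$ and Theorem~\ref{linear} (Section~\ref{sec:def}).

\smallskip\noindent
2. We construct the deformation over $\bN$ and compute its value on projective spaces (Section~\ref{sec:fg}). This produces enough elements of $\cA$ to meet the upper bound, and forces $\cR/p\simeq\bN$ (Section~\ref{sec:modp}).

\smallskip\noindent
3. Over $\cN$ itself, the construction deforms a functor on smooth $\Z$-algebras only. Evaluating it on $\mathbb F_p$ gives a ring which receives maps from both $\cR$ and $\cN_p$, and we compare them there (Section~\ref{sec:int}).

\subsection{Motivations and related work}

The rigidity of $\dR$ was first established over $\Z_p$ by Bhatt, Lurie and Mathew \cite[Thm.~10.1.2]{BLM}, and then over ordinary Artinian rings in \cite{Mon}. Li and Mondal \cite{LM} computed the multiplicative endomorphisms of $\dR$ over ordinary rings. Lahoti and Manam \cite{LaM} proved that the syntomification embeds in the moduli of ring stacks, and explain why the naive derived analogue of their theorem should fail. Our proofs do not use these results.

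Steenrod operations at the characteristic were constructed on motivic and syntomic cohomology by Annala and Elmanto \cite{AE} and by Carmeli and Feng \cite{CF}, after work of Frankland--Spitzweck and Primozic. Bachmann and Hopkins \cite{BH} recently determined the motivic Steenrod algebra at the characteristic. They deduce that the $p$-complete motivic stable stems of a field of characteristic $p$ are also governed by the Adams--Novikov $E_2$-page. Theorem~\ref{main} finds the same groups from the functor $\dR$ alone, and its proof uses no motivic homotopy theory.

We borrow two techniques. Section~\ref{sec:ext} follows the use of the de Rham complex in functor cohomology by Franjou, Lannes and Schwartz \cite{FLS}, and the principle of Cha\l upnik \cite{Cha} and Touz\'e \cite{Tou} that certain Ext groups are obtained by evaluating a functor on a graded vector space. Section~\ref{sec:fg} rests on the Hochschild homology of a formal group \cite{MRT,Mou}, whose additive case recovers the de Rham complex \cite{MRT,Rak}. The lowest operations on differential forms that we meet already occur in Mundinger's work on the Hochschild--Kostant--Rosenberg spectral sequence \cite{Mun}, where they arise from a first-order deformation of the additive formal group.

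\section{Extensions between functors on polynomial algebras}\label{sec:ext}

The goal of this section is an upper bound for the stable operations on $\dR$ (Theorem~\ref{ops}).

\begin{notation}
Let $\Poly$ be the category of finitely generated polynomial $k$-algebras, and put $\cD=\Fun(\Poly,D(k))$, with the pointwise tensor product and $t$-structure. Functors on $\Poly$ are extended to animated $k$-algebras by left Kan extension. We write $\cO$ for $P\mapsto P$ and $\Omega^a$ for $P\mapsto\Omega^a_{P/k}$. For an $\cO$-module $M$, we write $\varphi^h_*M$ for its restriction of scalars along the $h$-th power of Frobenius. Tensor products and symmetric and exterior powers are derived. ``Bounded below'' refers to homotopy groups. A complex $X$ has \emph{finite type} if it is bounded below with finite-dimensional homotopy groups, and then $\ps(X)=\sum_n\dim(\pi_nX)\,t^n$. Inequalities between series are coefficientwise. Finally, $\Vect_K$ is the category of finite-dimensional vector spaces over a field $K$, and $I$ and $S^d$ are the identity functor and the symmetric powers on it.
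\end{notation}

\subsection{Finiteness}

The functors $h_P=k[\Hom(P,-)]$ are compact projective generators of $\cD$, and $h_P\otimes h_Q=h_{P\otimes Q}$. An object of $\cD$ is \emph{pseudo-coherent} if it is represented by a bounded below complex of finite sums of the $h_P$. For $\cO$-modules we use $\cO\otimes h_P$ instead. Pseudo-coherent objects are stable under tensor products. The functor $I$ on $\Vect_k$ has a resolution by finite sums of the functors $V\mapsto k[V^n]$ \cite[Prop.~10.1]{FLS}. Thus $\cO$ is pseudo-coherent, and so is the object of $\cD$ underlying any pseudo-coherent $\cO$-module.

\begin{lemma}\label{pc}
The $\cO$-module $\Omega^a$ is pseudo-coherent for all $a$.
\end{lemma}

\begin{proof}
Call a connective $\cO$-module $N$ \emph{$m$-finite} if it receives a map with $m$-connective cofibre from a connective finite complex $N'$ of finite sums of the $\cO\otimes h_P$. It is pseudo-coherent if it is $m$-finite for all $m$.

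If $N$ is $m$-finite, so is $\wedge^aN$. Indeed, $\wedge^aN'\to\wedge^aN$ has $m$-connective cofibre, and $\wedge^aN'$ is a geometric realization of modules $\cO\otimes\wedge^ak[X]$, where $X$ is a finite disjoint union of representable functors. Finitely generated functors from finite sets to vector spaces are noetherian \cite{SS}, so $X\mapsto\wedge^ak[X]$ has a resolution by finite sums of the functors $X\mapsto k[X^n]$. Hence $\wedge^aN'$ is pseudo-coherent.

Hochschild homology $\HH=|\cO^{\otimes\bullet+1}|$ is a pseudo-coherent $\cO$-module with $\pi_a\HH=\Omega^a$. Suppose that $\Omega^1$ is $m$-finite, as is trivially the case for $m=0$. Then $\tau_{\ge2}\HH$ is $(m+2)$-finite. The cofibre $\Omega^1[1]$ of $\tau_{\ge2}\HH\to\tau_{\ge1}\HH$ is therefore $(m+3)$-finite, so $\Omega^1$ is $(m+2)$-finite. We conclude by induction.
\end{proof}

\subsection{Extensions of differential forms by functions}\label{sec:K}

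Here and in Section~\ref{sec:forms} we work with polynomial algebras over the perfect closure $K$ of $k(z)$. This is harmless. Restriction of $\cO$-modules along $P\mapsto P\otimes K$ has a left adjoint, which evaluates a functor on the $k$-algebra underlying a $K$-algebra. As $K$ is perfect, it sends $\Omega^a$ to $\Omega^a$. By Lemma~\ref{pc}, it follows that $\RHom_\cO(\Omega^a,-)$ over $K$ commutes with direct sums of discrete modules, and that $\RHom_\cO(\Omega^a,\varphi^h_*\Omega^j)$ over $K$ is obtained from the same complex over $k$ by extension of scalars. We let $K$ act on it through the untwisted action on $\Omega^j$.

Let $H$ be a strict polynomial functor over $K$, homogeneous of degree $d$, with finite-dimensional values. Since $\Sym$ is left adjoint to the forgetful functor,
\[
\Ext^*_K(H(\cO),\cO)=\Ext^*_{\Vect_K}\Big(H,\bigoplus_eS^e\Big)=\Ext^*_{\Vect_K}(H,S^d).
\]
The last two groups are taken among all functors from $\Vect_K$ to $K$-vector spaces. They agree because the scalar $z$ acts by $z^d$ on $H$ and by $z^e$ on $S^e$. By \cite[Thm.~1]{DT}, these groups are the colimit, over Frobenius twists, of the Ext groups of strict polynomial functors. We can therefore quote the following facts.
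\begin{enumerate}
\item[(a)] $\Ext^*(H,S^d)$ is concentrated in even degrees \cite{Cha}, \cite[\S4]{Tou}.
\item[(b)] $\Ext^n(I,I)$ has dimension one for even $n\ge0$, and the Frobenius $I^{(1)}\to S^p$ induces a surjection $\Ext^*(I^{(1)},I^{(1)})\to\Ext^*(I^{(1)},S^p)$ \cite[\S4]{FS}.
\item[(c)] The cup product $\Ext^*(I,I)^{\otimes d}\to\Ext^*(I^{\otimes d},S^d)$ is bijective \cite[\S1]{FFSS}.
\end{enumerate}
Let $T(H(\cO))$ be the graded dual of $\Ext^*_K(H(\cO),\cO)$, and extend $T$ additively to direct sums of such functors. Each $H(\cO)$ is a finitely generated functor, so $T$ is functorial for all natural transformations between these sums. Put $E=T(\cO)$.

\begin{lemma}\label{eval}
There are isomorphisms $T(H(\cO))\cong H(E)$ which are natural in $H$ and compatible with tensor products. For any natural transformation $\alpha\colon H_1(\cO)\to H_2(\cO)$ one has $T(H(\alpha))=H(T(\alpha))$. The multiplication of $\cO$ makes $E$ a polynomial ring $K[\mu]$ with $|\mu|=2$.
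\end{lemma}

\begin{proof}
By (a), the functor $H\mapsto T(H(\cO))$ is exact. Exact functors on strict polynomial functors of degree $d$, and maps between them, are determined by their values on $I^{\otimes d}$ with the action of $\Sigma_d$. Indeed, $I^{\otimes d}$ is injective with endomorphism ring $K[\Sigma_d]$, and the tensor products of divided powers, which are projective generators, are kernels of maps between sums of copies of $I^{\otimes d}$. The first assertion thus follows from (c). The second holds for $H=I^{\otimes d}$, hence for all $H$.

In particular $E$ is a graded commutative ring, and its Frobenius $E^{(1)}\to E$ is $T$ of the Frobenius $\phi\colon\cO^{(1)}\to\cO$. The dual map sends $x\in\Ext^*(\cO,\cO)$ to $x\circ\phi$. The relative Frobenius is a natural transformation of endofunctors of the category of polynomial $K$-algebras, so $x\circ\phi=\phi\circ x^{(1)}$. By (b) the dual map is surjective. Hence $E$ is reduced, and it has dimension one in each even degree.
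\end{proof}

\begin{proposition}\label{X}
For $h\ge0$, the complex $\RHom_\cO(\Omega^a,\varphi^h_*\cO)$ is $K$ for $a=0$, is $K[-2p^h]$ for $a=1$, and vanishes for $a\ge2$.
\end{proposition}

\begin{proof}
For a polynomial $K$-algebra $Q$, let $Q_n=\Sym^{\circ(n+1)}(Q)$ be its bar resolution. Then $\Omega^a$ is the realization of the simplicial $\cO$-module
\[
N_n(Q)=Q\otimes_{Q_n}\Omega^a_{Q_n}=Q\otimes_K\wedge^a(\Sym^{\circ n}Q).
\]
Its face maps are built, using composition, tensor products and the operations $\alpha\mapsto H(\alpha)$, from maps of strict polynomial functors and the multiplication $\Sym(Q)\to Q$. By Lemma~\ref{eval}, $T(N_\bullet^{(h)})=N_\bullet(E)^{(h)}$ as simplicial objects. The twist multiplies degrees by $p^h$.

For a free module $N=\cO\otimes_KH(\cO)$, the forgetful map
\[
\Ext^*_K(H(\cO)^{(h)},\cO)=\Ext^*_\cO(N,\varphi^h_*\cO)\longrightarrow\Ext^*_K(N^{(h)},\cO)
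\]
is the cup product with the Frobenius $\cO^{(h)}\to\cO$. So it is injective, and dual to the projection $(E\otimes H(E))^{(h)}\to H(E)^{(h)}$. The cosimplicial group $\Ext^*_\cO(N_\bullet,\varphi^h_*\cO)$ is therefore dual to $(K\otimes_EN_\bullet(E))^{(h)}$. Since $E=K[\mu]$, the latter is a resolution of $(K\otimes_E\Omega^a_{E/K})^{(h)}$. The spectral sequence of $N_\bullet$ degenerates and gives the result.
\end{proof}

\subsection{Extensions between differential forms}\label{sec:forms}

For $V\in\Vect_K$, let $K\oplus V$ be the trivial square-zero extension and put $\ell(V)=K\otimes_{K\oplus V}\mathbb L_{(K\oplus V)/K}$. This is a direct sum over weights $w\ge1$ of bounded complexes $\ell_w(V)$ of strict polynomial functors of degree $w$. Such functors extend to $D(K)$ so as to commute with sifted colimits and finite totalizations \cite[\S3]{BM}. The complex $\ell(K[-1])$ is weightwise dual to the free partition Lie algebra on one generator of degree $1$. By \cite[\S7]{BM}, its homotopy has the following basis:
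\begin{equation}\label{lie}
\text{one class of weight $p^i$ in degree $-1$ for each $i\ge0$, and one in degree $0$ for each $i\ge1$.}
\end{equation}

\begin{proposition}\label{hodge}
For $h\ge0$,
\[
\sum_{a,j,n}\dim\Ext^n_\cO\big(\Omega^a[-a],\varphi^h_*\Omega^j[-j]\big)\,y^at^n=\prod_{m\ge h}\frac{1+yt^{2p^m-1}}{1-yt^{2p^m-2}}.
\]
\end{proposition}

\begin{proof}
Algebra maps $\Sym_Q(\Omega^1_Q\otimes V^\vee)\to Q'$ are the same as algebra maps $Q\to Q'\otimes(K\oplus V)$. Hence precomposition with $Q\mapsto\Sym_Q(\Omega_Q^1\otimes V^\vee)$ is right adjoint to precomposition with $Q'\mapsto Q'\otimes(K\oplus V)$. The cotangent complex of $Q'\otimes(K\oplus V)$, pulled back to $Q'$, is $\Omega^1_{Q'}\oplus(Q'\otimes\ell(V))$. Writing $X^b=\RHom_\cO(\Omega^b,\varphi^h_*\cO)$, we obtain an isomorphism, natural in $V$,
\[
\bigoplus_j\RHom_\cO\big(\Omega^a,\varphi^h_*\Sym^j_\cO(\Omega^1\otimes V^\vee)\big)\simeq\bigoplus_{b+c=a}\RHom_K\big((\wedge^c\ell(V))^{(h)},X^b\big).
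\]
The scalar $z$ on $V$ acts by $z^j$ on the $j$-th summand on the left, and by $z^{p^hw}$ on the factor of weight $w$ on the right. So the $j$-th summand vanishes unless $j=p^hw$, and then it projects isomorphically to the factor of weight $w$.

Now let $V$ be the cosimplicial vector space corresponding to $K[-1]$, and pass to geometric realizations. For fixed $j$ these are finite colimits. Since $\Sym^j(\Omega^1[1])=\Omega^j[j]$, we find that $\RHom_\cO(\Omega^a,\varphi^h_*\Omega^j[j])$ is the part of weight $j/p^h$ in $\bigoplus_{b+c=a}X^b\otimes(\wedge^c\ell(K[-1]))^\vee$. A class of $\wedge^c\ell(K[-1])$ of weight $w$ and degree $e$, together with a class in $H^x(X^b)$, thus contributes $y^{a}t^{2p^hw+e+x-a}$ to the series.

Recall that $\wedge^c(K[-1])=K[-c]$ for all $c$. By \eqref{lie}, the classes of degree $-1$ give the factors $(1-yt^{2p^m-2})^{-1}$ for $m\ge h$, and those of degree $0$ give $1+yt^{2p^m-1}$ for $m>h$. By Proposition~\ref{X}, the $X^b$ give the remaining factor $1+yt^{2p^h-1}$.
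\end{proof}

\subsection{Operations on de Rham cohomology}

We return to the field $k$. Call $F\in\cD$ \emph{admissible} if $\RHom(F,\dR)$ lies in the category $D^+(k)$ of complexes with $H^n=0$ for $n\ll0$, and if $\RHom(F,\dR)\otimes V\to\RHom(F,\dR\otimes V)$ is an isomorphism for all $V\in D^+(k)$. Pseudo-coherent objects are admissible, since $\dR$ is coconnective.

\begin{construction}
For admissible $F$, let $\lambda(F)\in\mathrm{Pro}(D^b(k))$ corepresent $V\mapsto\RHom(F,\dR\otimes V)$. It lies in the full subcategory $D^+(k)^{\mathrm{op}}$ of bounded below pro-perfect complexes, and $\pi_n\lambda(F)$ is dual to $\Ext^n(F,\dR)$. We identify the objects of finite type in this subcategory with ordinary complexes. The K\"unneth formula for $\dR$ gives
\[
\RHom(h_P\otimes F,\dR\otimes V)=\RHom(F,\dR(P\otimes-)\otimes V)=\dR(P)\otimes\RHom(F,\dR)\otimes V.
\]
This computes the internal Hom from $F$ to $\dR\otimes V$. It follows that admissible objects are stable under tensor products and that $\lambda$ is symmetric monoidal. So the adjunction defining $\lambda$ passes to algebras: for an admissible $\Ei$-algebra $F$ and an $\Ei$-algebra $B$ in $D^b(k)$,
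\begin{equation}\label{adj}
\Map_{\CAlg(\cD)}(F,\dR\otimes B)\simeq\Map_{\CAlg}(\lambda(F),B).
\end{equation}
\end{construction}

Let $\Lambda$ be either $k$ or the sphere spectrum $\Sph$, and put $F_\Lambda=k\otimes_\Lambda F$. Then $\RHom(F_\Lambda,\dR)=\RHom_\Lambda(F,\dR)$. If $F$ is pseudo-coherent, so is $F_\Lambda$, by the Postnikov filtration of $k\otimes_\Lambda k$.

Let $\iota_h\colon\cO\to\dR$ be the map of algebras $f\mapsto f^{p^{h+1}}$. The $\iota_h$ for $h\ge0$ form a basis of $\Hom_\Lambda(\cO,\dR)$. Thus $\lambda(\cO_\Lambda)$ is a connective algebra with $\pi_0=\prod_{h\ge0}k$. For an $\cO$-module $F$ with $F_\Lambda$ admissible, let $\lambda(F_\Lambda)_h$ be the summand cut out by the $h$-th idempotent. The group $\Ext^*_\Lambda(F,\dR)$ is a comodule over $\bigoplus_hk\iota_h$, so it is the direct sum of the corresponding components.

\begin{lemma}\label{O}
We have $\pi_1\lambda(\cO)=0$. The algebra $\lambda(\cO)_0$ has finite type, and $\ps(\lambda(\cO_\Sph)_0)=1+t$.
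\end{lemma}

\begin{proof}
Let $\Omega^\bullet_e(V)$ be the part of weight $e$ in the de Rham complex of $\Sym(V)$, for $V\in\Vect_k$. By adjunction, $\RHom_\Lambda(\cO,\dR)=\bigoplus_e\RHom_\Lambda(I,\Omega_e^\bullet)$. Compose the coaction with evaluation at $x\in k[x]$ and with the projection $\dR(k[x])\to k[x]$. This gives a map $\Ext^*_\Lambda(\cO,\dR)\to k[x]\otimes\Ext^*_\Lambda(\cO,\dR)$ which is multiplication by $x^{p^{h+1}}$ on the $h$-th component. It is also induced by the maps $\Sym(V)\to\Sym(V)[x]$, $v\mapsto xv$, so it is multiplication by $x^e$ on the $e$-th summand. Hence the $h$-th component is the summand $e=p^{h+1}$.

For $e\ge2$ we have $\Ext^1(I,S^e)=0$ and $\Hom(I,S^{e-1}\otimes I)=0$ \cite{FLS}, which gives the first assertion. By the Cartier isomorphism, $\Omega^\bullet_p$ has cohomology $I$ in degrees $0$ and $1$, and none elsewhere. Each $\Ext^n_k(I,I)$ is finite-dimensional. Finally $\RHom_\Sph(I,I)=k$, because additive functors from $\Vect_k$ to spectra are equivalent to $k$-module spectra, with $I$ corresponding to $k$.
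\end{proof}

Put
\[
\Pi(t)=\prod_{m\ge1}\frac{1+t^{2p^m-1}}{1-t^{2p^m-2}}.
\]
Then $(1+t)\Pi(t)$ is the Poincar\'e series of the mod $p$ Steenrod algebra.

\begin{theorem}\label{ops}
The objects $\dR$ and $\dR_\Sph$ are admissible.
\begin{enumerate}
\item We have $\Hom(\dR,\dR)=k[\varphi]$, and $\Ext^n(\dR,\dR)=0$ for $n<0$ and for $n=1$.
\item The $\Ei$-algebras $\mathcal S:=\lambda(\dR)_0$ and $\cA:=\lambda(\dR_\Sph)_0$ are connective of finite type with $\pi_0=k$, and $\ps(\cA)\le(1+t)\Pi(t)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Regard $\dR$ as an $\cO$-module through $\iota_0$. The conjugate filtration is an exhaustive increasing filtration by $\cO$-modules with graded pieces $N^a=\Omega^a[-a]$. By the bar resolution,
\[
k\otimes_{\lambda(\cO_\Lambda)_h}\lambda(N^a_\Lambda)_h\quad\text{is dual to}\quad\RHom_\cO(N^a,\iota_{h*}\dR).
\]
The Hodge filtration on $\iota_{h*}\dR$ is complete, with graded pieces $\varphi^{h+1}_*\Omega^j[-j]$. By Proposition~\ref{hodge}, the tensor product above has finite type and is $a(2p-2)$-connective. For $h=0$, the sum over $a$ of its Poincar\'e series is at most $\Pi(t)$.

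The module $\lambda(N_\Lambda^a)_h$ is bounded below, over a connective algebra with $\pi_0=k$. So it is itself $a(2p-2)$-connective, for every $h$. The Postnikov filtration of the algebra gives
\[
\sum_a\ps(\lambda(N_\Lambda^a)_0)\le\ps(\lambda(\cO_\Lambda)_0)\,\Pi(t).
\]
By the connectivity estimate, the tower $\RHom_\Lambda(\mathrm{Fil}_a\dR,\dR\otimes V)$ is eventually constant in each degree, which proves admissibility. It also shows that $\Ext^n_\Lambda(\dR,\dR)\to\Ext^n_\Lambda(\cO,\dR)$ is bijective for $n\le0$ and injective for $n=1$. As $\varphi^h\iota_0=\iota_h$, both assertions now follow from Lemma~\ref{O}.
\end{proof}

\section{Deformation theory of the de Rham functor}\label{sec:def}

In this section we prove Theorem~\ref{linear} and the first part of Theorem~\ref{main}. The functor $\dR$ on $\Sm$ is left Kan extended from $\Poly$ \cite[Cor.~3.10]{Bha}. Over an Artinian $\Ei$-ring, base change to $k$ is conservative, so the same holds for any deformation. As in \cite[\S5.1]{Mon}, we may therefore replace $\Sm$ by $\Poly$.

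\subsection{Deformations without multiplication}

\begin{proof}[Proof of Theorem~\ref{linear}]
Let $F'$ denote crystalline cohomology with coefficients in $A$. The complex $\RHom_A(F,F')$ has a finite filtration with graded pieces $\RHom(\dR,\dR)\otimes\mathfrak m^i/\mathfrak m^{i+1}$. By Theorem~\ref{ops}(1), it has no cohomology in negative degrees, and the associated graded of its $H^0$ is $k[\varphi]\otimes\mathrm{gr}\,A$. So the identity of $\dR$ lifts to a map $F\to F'$, which is necessarily an isomorphism. For $F=F'$, the map $A[\varphi]\to\Hom_A(F',F')$ is bijective on graded pieces, hence bijective. The lifts of the identity are the elements of $1+\mathfrak m[\varphi]$.
\end{proof}

\subsection{Pro-representability}

We recall some generalities from \cite[\S\S5--6]{DAG}. A \emph{small extension} is a map of the form $A\times_{k\oplus k[n+1]}k\to A$ with $n\ge0$. Every Artinian $\Ei$-ring is obtained from $k$ by finitely many small extensions. A connective $\Ei$-ring $B$ is \emph{complete local} if $\pi_0B$ is a complete noetherian local ring with residue field $k$, over which each $\pi_nB$ is finitely generated. Such a ring is the limit of a tower of small extensions $A_N$ which is cofinal among Artinian $B$-algebras. If $(X_N)$ is a compatible system of bounded below $A_N$-modules, then $X=\lim X_N$ is bounded below and $X\otimes_BA_N\simeq X_N$.

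Lurie's form of Schlessinger's criterion \cite[\S6]{DAG} gives the following. Let $X$ be a formal moduli problem on Artinian $\Ei$-rings, such that $X(k\oplus k)$ is discrete and each $\pi_0X(k\oplus k[n])$ is finite. Then $X\simeq\Map(B,-)$ for a complete local $B$.

For any connective $\Ei$-ring $B$, let $\fX(B)$ be the space of functors from $\Poly$ to bounded below $\Ei$-algebras over $B$. The functor $\fX$ preserves fibre products along maps which are surjective on $\pi_0$ \cite[Thm.~16.2.0.2]{SAG}. For Artinian $B$, the space $\Def(B)$ is the fibre of $\fX(B)\to\fX(k)$ over $\dR$, so $\Def$ is a formal moduli problem. We use the same formula to define $\Def(k\oplus N)$ for any bounded connective complex $N$.

\begin{proposition}\label{rep}
There is a complete local $\Ei$-ring $\cR$ with $\pi_0\cR=\Z_p$, carrying a deformation $\dR^{\mathrm{univ}}$ of $\dR$, with the following properties.
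\begin{enumerate}
\item The map $\Map(\cR,B)\to\Def(B)$ is an equivalence if $B$ is Artinian, and also if $B=k\oplus N$ for any bounded connective complex $N$.
\item There is an equivalence $k\otimes_\cR k\simeq\cA$.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $\Def(k\oplus N)=\Omega\Def(k\oplus N[1])$ is the space of algebra maps $\dR\to\dR\otimes(k\oplus N[1])$ lifting the identity, that is, of derivations $\dR\to\dR\otimes N[1]$. The identity of $\dR$ corresponds to the augmentation of the factor $\mathcal S$ of $\lambda(\dR)$. By \eqref{adj},
\[
\Def(k\oplus N)\simeq\Map_k(k\otimes_{\mathcal S}L_{\mathcal S/k},N[1]),
\]
where $L$ denotes the cotangent complex of $\Ei$-rings. By Theorem~\ref{ops}, $k\otimes_{\mathcal S}L_{\mathcal S/k}$ is $2$-connective and of finite type. Schlessinger's criterion thus provides $\cR$, and $\dR^{\mathrm{univ}}$ is obtained as a limit. As $\Def(k\oplus k)$ is a point, $\pi_0\cR$ is a quotient of $\Z_p$. Crystalline cohomology maps it to every $\Z/p^n$, so $\pi_0\cR=\Z_p$. The complex $k\otimes_\cR L_\cR$ also has finite type. Hence both sides of (1), for $B=k\oplus N$, commute with filtered colimits of uniformly bounded $N$. This proves (1).

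For (2), let $B$ be an Artinian $k$-algebra. A $k$-algebra map $k\otimes_\cR k\to B$ consists of a second map of $\Ei$-rings $f\colon k\to B$ and an isomorphism of deformations $\dR\otimes_{k,f}B\simeq\dR\otimes_kB$. This is the same as a natural map of $\Ei$-rings $\dR\to\dR\otimes_kB$ lifting the identity; one recovers $f$ by evaluating at the initial object of $\Poly$. By \eqref{adj} applied to $\dR_\Sph$, it is the same as a map $\cA\to B$. Both algebras are connective of finite type with $\pi_0=k$, so their truncations are Artinian, and (2) follows from the Yoneda lemma.
\end{proof}

Consequently a deformation of $\dR$ over a complete local ring $B$ determines a map $\cR\to B$. If its values are bounded below, it is the base change of $\dR^{\mathrm{univ}}$, as one checks after reduction to $k$.

\section{Construction of deformations using formal groups}\label{sec:fg}

In this section $Z$ denotes either $\Z$ or $k$, and $\cM_Z$ is the moduli of formal groups over $Z$. Our goal is to deform the de Rham complex of smooth $Z$-algebras.

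\subsection{Sheaves on the moduli of formal groups}

Let $G$ be a formal group over a $Z$-algebra $B$. Let $J\subset\cO_G$ be the augmentation ideal, so that $\omega=J/J^2$. The Cartier dual $G^\vee$ is a flat affine group scheme, and its classifying prestack $S_G=BG^\vee$ is a commutative group object which plays the role of the circle \cite{MRT}.

Representations of $G^\vee$ are $J$-power torsion $\cO_G$-modules. Hence $R\Gamma(S_G,\cO)=B\oplus\omega^{-1}[-1]$. By the bar spectral sequence, $H^*(BS_G,\cO)$ is the tensor algebra on $\omega^{-1}$ in degree $2$. These identifications commute with base change. The top homotopy group of the augmentation ideal gives a canonical map $u\colon\omega^{-1}[-2]\to R\Gamma(BS_G,\cO)$. Inverting $u$, we obtain a quasi-coherent $\Ei$-algebra $\cT$ on $\cM_Z$. The powers of $u$ give an isomorphism, multiplicative up to homotopy,
\[
\cT\simeq\bigoplus_{n\in\Z}\omega^n[2n].
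\]
For a quasi-coherent complex $V$ on $\cM_Z$, put $\Psi(V)=R\Gamma(\cM_Z,V\otimes\cT)$. Let $\cN_Z=\Psi(\cO)$. In the notation of the introduction, $\cN=\cN_\Z$ and $\bN=\cN_k$.

Let $L$ be the Lazard ring tensored with $Z$, graded by weight (half the topological degree). We use the usual presentation of $\cM_Z$ by the graded Hopf algebroid $(L,L[b_1,b_2,\dots])$ \cite[App.~A2]{Rav}. Thus $V$ has an underlying graded complex of $L$-modules, and $R\Gamma(\cM_Z,V\otimes\omega^n)$ is the part of weight $n$ in its cobar complex. Say that $V$ has \emph{type $(c,w)$} if it is $c$-connective and this graded complex vanishes in weights less than $w$.

\begin{lemma}\label{kun}
If $V$ has type $(c,w)$, then $\Psi(V)$ is $(c+2w)$-connective, and $\Psi$ preserves colimits of objects of type $(c,w)$. If $V$ and $V'$ each have some type, then $\Psi(V)\otimes_{\cN_Z}\Psi(V')\simeq\Psi(V\otimes V')$.
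\end{lemma}

\begin{proof}
The $s$-th term $C^s(V)$ of the normalized cobar complex vanishes in weights less than $w+s$. So the $s$-th layer in the totalization computing $\Psi(V)$ is $\bigoplus_{n\ge w+s}C^s(V)_n[2n-s]$. This is $(c+2w+s)$-connective and preserves colimits in $V$, which proves the first two claims.

The last claim holds for $V=\omega^{-w}\otimes_ZC$ with $C$ a bounded below complex, because $\omega^{-w}\otimes\cT\simeq\cT[2w]$. In general, take $C=R\Gamma(\cM_Z,V\otimes\omega^w)$, which is the part of $V$ of weight $w$. The cofibre of $\omega^{-w}\otimes C\to V$ has type $(c,w+1)$. Iterating, and using the first claim, we see that the cofibre of the comparison map is arbitrarily connective.
\end{proof}

The same estimate on layers shows that
\begin{equation}\label{piN}
\pi_n\cN_Z=\bigoplus_{2w-s=n}H^s(\cM_Z,\omega^w),
\end{equation}
where only the terms with $0\le s\le w$ contribute. So $\cN_Z$ is connective, $\pi_0\cN_Z=Z$, and the higher homotopy groups are finite. In particular $\cN_p$ and $\bN$ are complete local.

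\subsection{Periodic homology of a formal group}

\begin{construction}
For a $Z$-algebra $P$, let $\HH^G(P)$ be the animated $B$-algebra of functions on the derived mapping space $\Map(S_G,\mathrm{Spec}\,P)$. For example $\HH^G(Z[x])=\Sym_B(B\oplus\omega[1])$. For smooth $P$, the Hochschild--Kostant--Rosenberg theorem of \cite[\S6.3]{MRT} and \cite{Mou} gives a natural isomorphism of graded algebras
\[
\pi_*\HH^G(P)=\bigoplus_i\Omega^i_{P/Z}\otimes_Z\omega^i.
\]
The group $S_G$ acts by translation, so $\HH^G(P)$ defines a quasi-coherent algebra on $BS_G$. Put
\[
\HP^G(P/Z)=R\Gamma(BS_G,\HH^G(P))[u^{-1}].
\]
A discrete sheaf on $BS_G$ is pulled back from $B$. So for smooth $P$, the Postnikov filtration of $\HH^G(P)$ induces a finite multiplicative filtration on $\HP^G(P/Z)$, with graded pieces
\begin{equation}\label{gr}
\Omega^i_{P/Z}\otimes\omega^i[i]\otimes\cT\simeq\Omega^i_{P/Z}[-i]\otimes\cT.
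\end{equation}
In particular $\HP^G(P/Z)$ commutes with base change in $B$, and defines a $\cT$-algebra on $\cM_Z$. We set
\[
F_Z(P)=R\Gamma(\cM_Z,\HP^G(P/Z))\in\CAlg_{\cN_Z}.
\]
By \eqref{gr}, we have $F_\Z(P)\otimes_\cN\bN\simeq F_k(P/p)$.
\end{construction}

Let $i\colon B\Gm\to\cM_Z$ classify the additive formal group with its scaling action. The following argument is a variant of the comparison with the de Rham complex in \cite{MRT,Rak}.

\begin{proposition}\label{isdef}
For smooth $P$ there is a natural isomorphism of $\Ei$-algebras $F_Z(P)\otimes_{\cN_Z}Z\simeq\Omega^\bullet_{P/Z}$.
\end{proposition}

\begin{proof}
We have $R\Gamma(B\Gm,i^*\cT)=Z$. Pullback along $i$ gives a map
\[
F_Z(P)\otimes_{\cN_Z}Z\to R\Gamma(B\Gm,i^*\HP^G(P/Z)).
\]
By \eqref{gr} and Lemma~\ref{kun} it is a filtered isomorphism, and the $n$-th graded piece is $\Omega^n_{P/Z}[-n]$. A filtered $\Ei$-algebra with such graded pieces lies in the heart of the Beilinson $t$-structure \cite[\S5.1]{BMS}. It is therefore the graded algebra $\Omega^*_{P/Z}$ with a natural differential $\delta$ satisfying the Leibniz rule.

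Write $\delta x=c(x)\,dx$ in $Z[x]$. Naturality and additivity force $c$ to be a constant, and then $\delta f=c\,df$ for every function $f$. To see that $c$ is a unit, consider the equivariant map $R\Gamma(S_G,\cO)^\vee\to\HH^G(Z[x])$, which picks out $x$ and $dx$. It shows that $cu$ is, up to sign, the $k$-invariant of the regular representation $R\Gamma(S_G,\cO)$ on $BS_G$. That representation has global sections $B$, so its $k$-invariant generates $H^2(BS_G,\cO)$. Hence $c=\pm1$ over $\Z$, and over $k$ by base change. From $\delta^2=0$ we get $\delta=c\,d$ in all degrees. Rescaling $\Omega^n$ by $c^n$ finishes the proof.
\end{proof}

\subsection{Projective spaces}

Now let $Z=k$. We define the value of a functor on $\mathbb P^n$ as the finite limit over the standard affine cover. The Frobenius of $\mathbb P^n$ preserves this cover.

\begin{lemma}\label{Pn}
There is an isomorphism $F_k(\mathbb P^n)\simeq\Psi(\cO_G/J^{n+1})$ under which Frobenius corresponds to pullback along $[p]\colon G\to G$.
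\end{lemma}

\begin{proof}
The Postnikov filtrations induce a filtration on $\HH^G(\mathbb P^n)$ with graded pieces $R\Gamma(\mathbb P^n,\Omega^j)[j]\otimes\omega^j=\omega^j$ for $0\le j\le n$. Hence $\HH^G(\mathbb P^n)$ is discrete, and $\HP^G(\mathbb P^n)=\HH^G(\mathbb P^n)\otimes\cT$. It remains to identify $\HH^G(\mathbb P^n)$, naturally in $(B,G)$.

The universal character of $G^\vee$ is a pointed map $G\to\Map(S_G,B\Gm)$, compatible with multiplication by $p$. On \v Cech nerves of the base points it gives a map of simplicial derived schemes $(\Omega G)^\bullet\to\Map(S_G,\Gm^\bullet)$. Together with the cocycle of $\cO(1)$, this gives filtered maps
\[
\cO_G=\Tot\cO((\Omega G)^\bullet)\longleftarrow\Tot\HH^G(\Gm^\bullet)\longrightarrow\HH^G(\mathbb P^n).
\]
The filtrations are complete, and on the left we get the $J$-adic one. The map $\pi_1\HH^G(\Gm)\to\pi_1\cO(\Omega G)=\omega$ restricts on invariant forms to the dual of the isomorphism $\mathrm{Lie}(G)\cong H^1(S_G,\cO)$. Moreover the invariant forms on $\Gm^\bullet$ compute $\Tot\Omega^j(\Gm^\bullet)$, since $\Gm$ is linearly reductive. So the left arrow is an isomorphism on graded pieces, hence an isomorphism.

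On graded pieces, the right arrow is the restriction $H^j(B\Gm,\Omega^j)\to H^j(\mathbb P^n,\Omega^j)$. It therefore identifies $\HH^G(\mathbb P^n)$ with $\cO_G/J^{n+1}$. Finally, Frobenius raises the cocycle to the $p$-th power.
\end{proof}

\section{The universal deformation ring}

In this final section we prove the rest of Theorem~\ref{main} and deduce its corollaries.

\subsection{The ring modulo $p$}\label{sec:modp}

By Proposition~\ref{isdef}, $F_k$ is a deformation of $\dR$ over $\bN$. It is classified by a map $\cR\to\bN$, and $F_k=\dR^{\mathrm{univ}}\otimes_\cR\bN$. Put $\overline\cA=k\otimes_{\bN}k$. By Proposition~\ref{rep}(2) we get a map $\cA\to\overline\cA$.

\begin{proposition}\label{surj}
We have $\ps(\overline\cA)=\Pi(t)$, and $\pi_*\cA\to\pi_*\overline\cA$ is surjective.
\end{proposition}

\begin{proof}
The morphism $i\colon B\Gm\to\cM_k$ is affine, and the graded $L$-module underlying $i_*\cO$ is $k[b_1,b_2,\dots]$. We have $\Psi(i_*\cO)=k$. By Lemma~\ref{kun}, for $V$ of any type, $k\otimes_{\bN}\Psi(V)=\Psi(i_*i^*V)$. This is the fibre $i^*V$, with its part of weight $w$ shifted up by $2w$. Taking $V=i_*\cO$ gives an isomorphism of rings
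\[
\pi_*\overline\cA\cong\Tor^L_*(k,k[b_1,b_2,\dots]),
\]
in which the part of $\Tor_s$ of weight $w$ has degree $s+2w$.

Let $v_m$ be the coefficient of $x^{p^m}$ in the $p$-series. By Lazard's theorem \cite[App.~A2]{Rav}, $L$ is polynomial on the $v_m$ for $m\ge1$, which map to zero in $k[b_1,b_2,\dots]$, and on elements which map to $b_j$ modulo decomposables, for $j+1$ not a power of $p$. Hence
\[
\pi_*\overline\cA=k[\xi_1,\xi_2,\dots]\otimes\wedge(\tau_1,\tau_2,\dots),
\]
where $\xi_m=b_{p^m-1}\in\Tor_0$ and $\tau_m\in\Tor_1$ have weight $p^m-1$. This gives the Poincar\'e series.

For an $\Ei$-ring $R$ over $k$ and an $R$-module $X$, the coaction $k\otimes_RX\to(k\otimes_Rk)\otimes_k(k\otimes_RX)$ has matrix coefficients in $\pi_*(k\otimes_Rk)$. They are compatible with base change in $R$. So the matrix coefficients of any $\bN$-module extended from $\cR$ lie in the image of $\pi_*\cA$. By Lemma~\ref{Pn}, this applies to $\Psi(V)$ and $\Psi(W)$, where $V=\cO_G/J^{n+1}$ and $W$ is the cone of $[p]^*\colon V\to V$. By Lemma~\ref{kun}, their matrix coefficients are those of the coactions on $i^*V$ and $i^*W$. Take $n\ge p^m$.

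The coaction on $x\in i^*V$ is the universal strict automorphism of the additive formal group, or its inverse. The coefficient of $x^{p^m}$ is $\pm\xi_m$ modulo decomposables.

Next, $i^*W=i^*V\oplus i^*V[1]$. Let $\tau$ be the matrix coefficient from $x\in i^*V[1]$ to $x^{p^m}\in i^*V$. It lies in $\Tor_1$ and has weight $p^m-1$. Consider the graded map $L\to k[\epsilon]/\epsilon^2$ sending $v_m$ to $\epsilon$ and the other generators to zero. It induces a ring map $\pi_*\overline\cA\to\Tor_*^{k[\epsilon]/\epsilon^2}(k,k)$, which kills the decomposable elements of $\Tor_1$. Over $k[\epsilon]/\epsilon^2$ we have $[p](x)=\epsilon x^{p^m}$. So our two basis elements span a direct summand of the pullback of $W$, namely the cone of $\epsilon$. The matrix coefficient of this cone generates $\Tor_1^{k[\epsilon]/\epsilon^2}(k,k)$. Thus $\tau$ is indecomposable.

The image of $\pi_*\cA$ is a subring containing a generator in each of the required bidegrees, so it is everything.
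\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Put $Y=k\otimes_\cR\bN$. It is connective of finite type with $\pi_0Y=k$, and $k\otimes_Y\cA=\overline\cA$. Lift a basis of $\pi_*\overline\cA$ to $\pi_*\cA$. By Nakayama's lemma, $\cA$ is the free $Y$-module on these lifts. Theorem~\ref{ops} and Proposition~\ref{surj} now give
\[
\ps(Y)\,\Pi(t)=\ps(\cA)\le(1+t)\,\Pi(t).
\]
Let $U$ be the fibre of $\cR\to\bN$. It is connective, and $\pi_0U$ surjects onto $p\Z_p$, so $\pi_1Y\ne0$. The inequality then forces $\ps(Y)=1+t$. Hence $k\otimes_\cR U=k$, and $U$ is free of rank one. The map $U\to\cR$ is multiplication by a generator of $p\Z_p$, so $\bN\simeq\cR/p$.
\end{proof}

\begin{remark}\label{endo}
It follows that \emph{every} $\cR$-linear map $\cR/p\to\bN$ which is surjective on $\pi_0$ is an equivalence, since it becomes one after base change to $\Z_p$.
\end{remark}

\begin{remark}
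The proof shows that the bound in Theorem~\ref{ops}(2) is attained. Thus the summand $h=0$ of the stable operations on $\dR$, viewed as a functor to spectra, has the same dimension in each degree as the Steenrod algebra.
\end{remark}

\subsection{The integral homotopy groups}\label{sec:int}

Extend $F_\Z$ and $F_k$ from polynomial algebras to animated algebras by left Kan extension. For an Artinian $\cN$-algebra $A$ and $P\in\Poly$, put
\[
C_A=F_\Z(k)\otimes_\cN A,\qquad\Phi_A(P)=F_\Z(P)\otimes_\cN A,
\]
where $k$ and $P$ are regarded as $\Z$-algebras. By Proposition~\ref{isdef}, $\Phi_k(P)=\dR(P\otimes_\Z k)$. In particular $D:=C_k$ is the derived de Rham cohomology of $k\otimes_\Z k$. By the conjugate filtration, $D$ is concentrated in degrees $0$ and $1$. Hence every $C_A$ is connective. Let $C$ be the limit of the $C_A$ over a tower defining $\cN_p$. It is a connective $\cN_p$-algebra with $C\otimes_\cN k=D$.

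If $A$ is an $\bN$-algebra, then $\Phi_A(P)=F_k(P\otimes_\Z k)\otimes_{\bN}A$. The multiplication $k\otimes_\Z k\to k$ therefore induces a map of $\cN$-algebras $\bar\rho\colon C\to\bN$.

\begin{lemma}\label{lift}
There is a map of $\Ei$-rings $\theta\colon\cR\to C$ such that $\bar\rho\theta$ classifies $F_k$.
\end{lemma}

\begin{proof}
The derived de Rham cohomology of an animated $k$-algebra is the reduction modulo $p$ of its absolute prismatic cohomology \cite[Thm.~5.2]{BS}, \cite[\S\S4.4, 4.6]{BL}. It is therefore a functor of the underlying animated ring. Apply this to the ring map $P\to P\otimes_\Z k=P\otimes_k(k\otimes_\Z k)$. By the K\"unneth formula we get a natural isomorphism of $D$-algebras
\begin{equation}\label{triv}
\dR(P)\otimes_kD\simeq\Phi_k(P).
\end{equation}
In particular $\Phi_A$ is a point of $\fX(C_A)$. Let $\mathcal Y(A)$ be the fibre of $\Map(\cR,C_A)\to\fX(C_A)$ over it. The composite $\cR\to k\to D$ and \eqref{triv} define a point $y\in\mathcal Y(k)$.

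We claim that the fibre of $\mathcal Y(A)\to\mathcal Y(k)$ over $y$ is contractible. The functor $\mathcal Y$ preserves the fibre products defining small extensions. So we may assume that $A=k\oplus k[n]$, with $\cN$ acting through $k$. Then $C_A=D\oplus D[n]$. The lifts of $\cR\to D$ to $C_A$ form the space $\Map(\cR,k\oplus D[n])$. The deformations of $\dR\otimes D$ over $C_A$ form the space of derivations $\dR\to\dR\otimes D[n+1]$, which is $\Def(k\oplus D[n])$. These agree by Proposition~\ref{rep}(1), and the claim follows.

We obtain compatible maps $\cR\to C_A$ inducing $\Phi_A$. Let $\theta$ be their limit. For an Artinian $\bN$-algebra $A$, the multiplication $P\otimes_\Z k\to P$ gives a map $\Phi_A(P)\otimes_{C_A}A\to F_k(P)\otimes_{\bN}A$. Under \eqref{triv} it reduces to the identity of $\dR(P)$. So it is an isomorphism of deformations, and $\bar\rho\theta$ classifies $F_k$.
\end{proof}

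\begin{lemma}\label{retract}
The map $\bar\rho$ lifts to an $\cN$-linear map $\rho\colon C\to\cN_p$. For odd $p$, the lift can be chosen multiplicative up to homotopy.
\end{lemma}

\begin{proof}
The ring $\lim_nC_{\Z/p^n}$ is the $p$-completed derived de Rham cohomology of $k$ over $\Z$, that is, the derived crystalline cohomology of $k\otimes_\Z k$. The multiplication $k\otimes_\Z k\to k$ maps it to $\Z_p$. This ring map $C\to\Z_p$ agrees with $\bar\rho$ over $k$, so we get a map $C\to\bN\times_k\Z_p$. The fibre of $\cN_p\to\bN\times_k\Z_p$ is $\tau_{\ge1}\cN_p$.

The complex $\RHom_\cN(C,k)=D^\vee$ is $(-1)$-connective. Hence, if $X$ is an $n$-connective $\cN$-module whose homotopy groups are finite $p$-groups, then $\RHom_\cN(C,X)$ is $(n-1)$-connective. The obstruction to lifting our map to $\cN_p$ lies in $\pi_0\RHom_\cN(C,(\tau_{\ge1}\cN_p)[1])$, so it vanishes.

Similarly, $\RHom_\cN(C\otimes_\cN C,X)$ is $(n-2)$-connective. The two maps $C\otimes_\cN C\to\cN_p$ which express the multiplicativity of $\rho$ agree after projection to $\Z_p$. So their difference lifts to $\tau_{\ge1}\cN_p$. For odd $p$ this module is $3$-connective (see \eqref{low} below), and the difference is null.
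\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Consider the map of spectra $f=\rho\theta\colon\cR\to\cN_p$. Its reduction modulo $p$ is the composite
\[
\cR/p\longrightarrow C/p=C\otimes_\cN\bN\longrightarrow\bN.
\]
The first arrow is $\cR$-linear. The second is the $\bN$-linear extension of $\bar\rho$. It is a ring map, hence $C$-linear. By Lemma~\ref{lift}, $f/p$ is therefore $\cR$-linear for the module structure on $\bN$ used in Section~\ref{sec:modp}. It is surjective on $\pi_0$, so it is an equivalence by Remark~\ref{endo}. Both spectra are $p$-complete, so $f$ is an equivalence. The remaining assertions follow from \eqref{piN} and Lemma~\ref{retract}.
\end{proof}

\subsection{Consequences}

In low degrees, the Adams--Novikov $E_2$-page is well known \cite[\S4.4]{Rav}:
\begin{equation}\label{low}
\pi_n\cN_p=0\ \text{ for }0<n<2p-3,\qquad\pi_{2p-3}\cN_p=\Z/p.
\end{equation}

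\begin{proof}[Proof of Corollary~\ref{AM}]
Put $r=2p-3$. By \eqref{low}, the unit $\Sph_p\to\cR$ is an isomorphism on $\pi_n$ for $n<r$. If $\pi_iA=0$ for $i\ge r$, it follows that $\Map(\cR,A)=\Map(\Sph_p,A)$ is contractible.

The spectrum $\cR\simeq\cN_p$ admits a $\Z$-module structure, so the unit vanishes on $\pi_n$ for $n>0$. The first nonzero homotopy group of its cofibre is thus $\Z/p$ in degree $r$. By \cite[Thm.~7.4.3.1]{HA}, the same is true of $k\otimes_\cR L_\cR$. Hence $\Def(k\oplus k[m])$ is contractible for $m<r$. For $m\ge r$ it is $(m-r)$-truncated with $\pi_{m-r}=k$. The case $m=r$ gives the last assertion.

Now suppose that the top nonzero homotopy group of $A$ is in degree $n\ge r$. We may assume that $\Def(A)$ is nonempty. A line in the socle of $\pi_nA$ gives a small extension $A\to A'$ with fibre $k[n]$. By induction on small extensions, $\Def(A')$ is $(n-r)$-truncated. Every nonempty fibre of $\Def(A)\to\Def(A')$ is equivalent to $\Def(k\oplus k[n])$. So $k$ injects into $\pi_{n-r}\Def(A)$, and $\Def(A)$ is not contractible.
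\end{proof}

\begin{proof}[Proof of Corollary~\ref{nolift}]
A deformation over a complete local ring $B$ gives a map $\cR\to B$. By Theorem~\ref{main}(3), $B/p\simeq B\otimes_\cR\bN$ is then an algebra over $\mathbb F_p$, so $B$ is $K(1)$-acyclic. This fails for the $p$-completions of $\Sph$, $ku$ and $MU$.
\end{proof}

\begin{remark}
We have identified $\cR/p$ as an $\Ei$-ring, but $\cR$ itself only as a spectrum, and for odd $p$ as a ring up to homotopy. We do not know whether $\cR$ and $\cN_p$ are equivalent as $\Ei$-rings. By the proof above, it would suffice to choose the map $\rho$ of Lemma~\ref{retract} to be a map of $\Ei$-algebras over $\cN$.
\end{remark}

\begin{thebibliography}{FFSS99}

\bibitem[AE25]{AE} T.~Annala and E.~Elmanto, \emph{Motivic Steenrod operations at the characteristic via infinite ramification}, 2025, arXiv:2506.05585.

\bibitem[BH26]{BH} T.~Bachmann and M.~J. Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces at the characteristic}, 2026, arXiv:2611.02320.

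\bibitem[Bha12]{Bha} B.~Bhatt, \emph{$p$-adic derived de Rham cohomology}, 2012, arXiv:1204.6560.

\bibitem[BL22]{BL} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, 2022, arXiv:2201.06120.

\bibitem[BLM21]{BLM} B.~Bhatt, J.~Lurie, and A.~Mathew, \emph{Revisiting the de Rham--Witt complex}, Ast\'erisque \textbf{424} (2021).

\bibitem[BM19]{BM} L.~Brantner and A.~Mathew, \emph{Deformation theory and partition Lie algebras}, 2019, arXiv:1904.07352.

\bibitem[BMS19]{BMS} B.~Bhatt, M.~Morrow, and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019), 199--310.

\bibitem[BS22]{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. \textbf{196} (2022), 1135--1275.

\bibitem[CF25]{CF} S.~Carmeli and T.~Feng, \emph{Prismatic Steenrod operations and arithmetic duality on Brauer groups}, 2025, arXiv:2507.13471.

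\bibitem[Cha05]{Cha} M.~Cha\l upnik, \emph{Extensions of strict polynomial functors}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{38} (2005), 773--792.

\bibitem[DT24]{DT} A.~Djament and A.~Touz\'e, \emph{Homology of strict polynomial functors over $\mathbb F_p$-linear additive categories}, 2024, arXiv:2407.10502.

\bibitem[FFSS99]{FFSS} V.~Franjou, E.~Friedlander, A.~Scorichenko, and A.~Suslin, \emph{General linear and functor cohomology over finite fields}, Ann. of Math. \textbf{150} (1999), 663--728.

\bibitem[FLS94]{FLS} V.~Franjou, J.~Lannes, and L.~Schwartz, \emph{Autour de la cohomologie de Mac Lane des corps finis}, Invent. Math. \textbf{115} (1994), 513--538.

\bibitem[FS97]{FS} E.~Friedlander and A.~Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. \textbf{127} (1997), 209--270.

\bibitem[LaM25]{LaM} D.~Lahoti and D.~Manam, \emph{Cohomology theories in the moduli of ring stacks}, 2025, arXiv:2510.09582.

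\bibitem[LM21]{LM} S.~Li and S.~Mondal, \emph{On endomorphisms of the de Rham cohomology functor}, 2021, arXiv:2109.04303.

\bibitem[Lur11]{DAG} J.~Lurie, \emph{Derived algebraic geometry XII: Proper morphisms, completions, and the Grothendieck existence theorem}, 2011.

\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Lur18]{SAG} J.~Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem[Mon22]{Mon} S.~Mondal, \emph{$\mathbb G_a^{\mathrm{perf}}$-modules and de Rham cohomology}, Adv. Math. \textbf{409} (2022).

\bibitem[Mou24]{Mou} T.~Moulinos, \emph{Filtered formal groups, Cartier duality, and derived algebraic geometry}, \'Epijournal G\'eom. Alg\'ebrique \textbf{8} (2024), Art.~2.

\bibitem[MRT22]{MRT} T.~Moulinos, M.~Robalo, and B.~To\"en, \emph{A universal Hochschild--Kostant--Rosenberg theorem}, Geom. Topol. \textbf{26} (2022), 777--874.

\bibitem[Mun24]{Mun} J.~Mundinger, \emph{On the differentials of the Hochschild--Kostant--Rosenberg spectral sequence}, 2024, arXiv:2410.01894.

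\bibitem[Rak20]{Rak} A.~Raksit, \emph{Hochschild homology and the derived de Rham complex revisited}, 2020, arXiv:2007.02576.

\bibitem[Rav86]{Rav} D.~Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem[SS17]{SS} S.~Sam and A.~Snowden, \emph{Gr\"obner methods for representations of combinatorial categories}, J. Amer. Math. Soc. \textbf{30} (2017), 159--203.

\bibitem[Tou12]{Tou} A.~Touz\'e, \emph{Troesch complexes and extensions of strict polynomial functors}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012), 53--99.

\end{thebibliography}

\end{document}
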